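\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\nm}[1]{\left\Vert#1\right\Vert}
\newcommand{\br}[1]{\left\langle#1\right\rangle}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}}
\def\e{\epsilon}\def\p{\partial}\def\ls{\lesssim}\def\R{\mathbb{R}}
\def\sm{\sqrt{\mu}}\def\A{\mathscr{A}}\def\B{\mathscr{B}}
\def\E{\mathcal{E}}\def\HH{\mathcal{H}}\def\dd{\mathfrak{d}}

\begin{document}
\title{Asymptotic Analysis of Transport and Boltzmann Equations\\ in Lipschitz Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the steady neutron transport equation and the steady hard-sphere Boltzmann equation in an arbitrary bounded Lipschitz domain of $\R^3$, as the Knudsen number $\e$ tends to zero. For the linear equations we prove $L^2$ and $L^\infty$ estimates that are uniform in $\e$, and the diffusive limit for all square-integrable in-flow data. For the nonlinear equation we allow bounded measurable in-flow or wall data of any size, subject to Leray's flux condition if the boundary is disconnected. We construct nonnegative solutions whose fluctuations are uniformly bounded and converge strongly, along subsequences, to solutions of the Navier--Stokes--Fourier system. The flat Milne problem gives the boundary values almost everywhere.

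The proof uses three tools: (1) an adjoint Hilbert expansion shifted into the domain; (2) an $L^2$--Morrey--$L^\infty$ framework; (3) a weak blow-up which identifies the boundary layer without differentiating it.
\end{abstract}

\section{Introduction}

\subsection{Problem Presentation}

Let $\Omega\subset\R^3$ be a bounded connected open set whose boundary is locally a Lipschitz graph. The outward normal $n$ exists almost everywhere. Put $v_n=v\cdot n$, and split $\gamma=\p\Omega\times\R^3$, with measure $|v_n|\,dv\,dS$, into $\gamma_\pm=\{\pm v_n>0\}$. We consider the steady Boltzmann equation $\e v\cdot\nabla_x\mathfrak F=Q(\mathfrak F,\mathfrak F)$, where $Q$ is the symmetrized hard-sphere operator. With $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $\mathfrak F=\mu+\e\sm f$, it reads
\begin{equation}\label{BE}
v\cdot\nabla_xf+\e^{-1}Lf=\Gamma(f,f)\quad\text{in }\Omega\times\R^3,
\end{equation}
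where $\Gamma(f,h)=\mu^{-1/2}Q(\sm f,\sm h)$ and $Lf=-2\Gamma(\sm,f)=\nu f-Kf$. The projection onto $\ker L$ is
\[
Pf=\Big(\rho+u\cdot v+\theta\,\frac{|v|^2-3}{2}\Big)\sm,\qquad\text{and we set}\quad f^\perp=f-Pf,\quad m=(u,\theta),\quad p=\rho+\theta.
\]
Let $\br{\cdot,\cdot}$ and $|\cdot|_v$ be the inner product and norm of $L^2_v$, and let $|f|_\nu=|\nu^{1/2}f|_v$. For $q<\infty$, $\nm f_q$ is the norm of $L^q(\Omega;L^2_v)$. In the interior and on the boundary, $\nm f_\infty=\operatorname{ess\,sup}(1+|v|)^3|f|$. We impose one of two boundary conditions.
\begin{itemize}
\item[(I)] \emph{In-flow.} $f=g^\e$ on $\gamma_-$, where $\sup_\e\nm{g^\e}_\infty<\infty$, $\mu+\e\sm g^\e\ge0$, and $g^\e\to g$ in $L^2(\gamma_-)$. Every $g$ with $\nm g_\infty<\infty$ occurs: take $g^\e=\max(g,-\sm/\e)$.
\item[(D)] \emph{Diffuse reflection.} Given $u_w,\theta_w\in L^\infty(\p\Omega)$ with $u_w\cdot n=0$, put $T=1+\e\theta_w$. We require $\int_\Omega\rho=0$ and
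\[
\mathfrak F=M_w\int_{v'_n>0}\mathfrak F\,v_n'\,dv'\ \text{ on }\gamma_-,\qquad M_w=\frac1{2\pi T^2}\,e^{-|v-\e u_w|^2/(2T)}.
\]
\end{itemize}
We also consider the linear in-flow problem
\begin{equation}\label{LE}
v\cdot\nabla_xf+\e^{-1}Lf=0,\qquad f=g\ \text{ on }\gamma_-.
\end{equation}
Here $L$ may also be the neutron transport operator $Lf=f-\theta$, with $v\in\mathbb S^2$ and $\theta=Pf$ the average of $f$. Our aim is to describe these solutions as $\e\to0$.

\subsection{Background and Methods}

\subsubsection*{Smooth Domains}
The classical approach adds a half-space boundary layer to the Hilbert expansion and estimates the remainder \cite{BLP,BSS}. Wu and Guo \cite{WG} showed that the grazing singularity of the layer destroys this expansion in $L^\infty$. Using a geometric correction, Wu \cite{Wu} proved an $L^\infty$ expansion for neutron transport in convex $C^3$ domains of $\R^3$. That paper is our starting point. Guo and Wu \cite{GW} later obtained the $L^2$ limit in non-convex $C^3$ domains.

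For the Boltzmann equation, Esposito, Guo, Kim and Marra \cite{EGKM} treated (D) in $C^3$ domains, with small $\theta_w\in W^{1,\infty}$. Ouyang and Wu \cite{OW1} treated (I) in $C^3$ domains, with small data having three tangential derivatives. The $L^\infty$ bounds in both papers lose a factor $\e^{-1/2}$. An $L^\infty$ limit for (D) in smooth convex domains is given in \cite{WO}.

\subsubsection*{Non-Smooth Domains}
Egger and Schlottbom \cite{ES} treat linear transport in Lipschitz domains, in a scaling with small in-flow data. Ouyang and Wu \cite{OW2} recently treated neutron transport with a leading-order layer in planar polygons, for sidewise regular data. They obtain $L^2$ convergence in simple polygons and, by constructing wedge layers, an $L^\infty$ expansion in convex ones. We know of no earlier result with a leading-order layer in general Lipschitz domains, and of no hydrodynamic limit for \eqref{BE} in a domain with edges or with discontinuous data.

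There are three obstacles. The normal is only measurable, so a boundary layer cannot be differentiated along $\p\Omega$. The $H^2$ elliptic estimates behind the usual kernel estimates are false. Finally, the Boltzmann equation has no maximum principle.

\subsubsection*{Current Paper}
We estimate $f$ itself, and expand only the test function.
\begin{itemize}
\item \emph{Shifted adjoint expansion.} As in \cite{GW,OW1}, two test functions are combined to cancel a term of order $\e^{-1}$. We evaluate the second one at points moved a distance of order $\e$ into $\Omega$. The error is controlled by square function and nontangential estimates, which Shen \cite{Sh17} used in a similar way in homogenization.
\item \emph{$L^2$--Morrey--$L^\infty$ framework.} The flux of $|f|_v^2$ is $2pu$ up to microscopic terms, and $p$ is almost constant. This gives an energy estimate on every ball of radius $R\gg\e$. We pair it with the adjoint Green function. The sum over scales converges in three dimensions, for the same reason as in the Stokes maximum principle \cite{Sh95}. Guo's $L^2$--$L^\infty$ argument \cite{Guo} is then needed only at scale $\e$, where it loses nothing.
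\item \emph{Weak blow-up.} We stretch the vertical variable of a Lipschitz chart. The slope of the graph is then a bounded coefficient independent of that variable, so weak limits solve the Milne problem.
\end{itemize}

\subsection{Main Theorem}

For a unit vector $n$, a \emph{Milne solution} is a function $\Phi(\eta,v)$, $\eta>0$, such that
\begin{equation}\label{milne}
-v_n\p_\eta\Phi+L\Phi=0,\qquad |\Phi|_\nu\in L^2_{\rm loc}[0,\infty),\quad |\Phi^\perp|_\nu\in L^2(0,\infty),\quad \Phi(0)\in L^2(|v_n|dv).
\end{equation}
It has an end state $\Phi_\infty\in\ker L$, with coefficients $u_\infty,\theta_\infty,p_\infty$ (Lemma \ref{Milne}). A \emph{Knudsen layer} for $g\in L^2(\gamma_-)$ is a measurable family of Milne solutions for $n=n(y)$, $y\in\p\Omega$, with $\Phi(0)\in L^2(\gamma)$ and
\begin{equation}\label{layer}
\Phi(0)=g\ \text{ on }\gamma_-,\qquad p_\infty\text{ constant on }\p\Omega,\qquad \int_{\p\Omega}u_\infty\cdot n=0.
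\end{equation}
These are the conditions used in \cite{OW1} for smooth domains. The last two are void for neutron transport. The fluid boundary value $m_b=(u_b,\theta_b)$ is $(u_\infty,\theta_\infty)$ for in-flow, and $(u_w,\theta_w)$ for (D). The fluid system is
\begin{equation}\label{NSF}
\lambda u\cdot\nabla u+\nabla\mathfrak p=\kappa_1\Delta u,\qquad\nabla\cdot u=0,\qquad\tfrac52\lambda u\cdot\nabla\theta=\kappa_2\Delta\theta,\qquad m|_{\p\Omega}=m_b,
\end{equation}
with $\kappa_1,\kappa_2$ from \eqref{kappa}. Since $m_b$ is rough, \eqref{NSF} is understood by transposition, see \eqref{vw}.

\begin{theorem}[Linear Diffusive Limit]\label{T1}
Let $L$ be the neutron transport operator or the linearized Boltzmann operator. There are $C,\e_0>0$, depending only on $\Omega$ and $L$, such that for $\e<\e_0$ and $g\in L^2(\gamma_-)$, problem \eqref{LE} has a unique solution $f^\e$, and
\begin{equation}\label{main}
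\nm{f^\e}_2\le C\nm g_{L^2(\gamma_-)},\qquad \nm{f^\e}_\infty\le C\nm g_\infty.
\end{equation}
The datum $g$ has exactly one Knudsen layer $\Phi$, and
\[
\nm{f^\e-f_0}_2+\nm{f^\e-\Phi(0)}_{L^2(\gamma)}\to0\quad\text{as }\e\to0.
\]
Here $f_0=Pf_0$ has $p=p_\infty$, and its $m$ solves \eqref{NSF} with $\lambda=0$. For neutron transport, $f_0$ is the harmonic function with boundary value $\theta_\infty$.
\end{theorem}

\begin{theorem}[Hydrodynamic Limit]\label{T2}
Consider \eqref{BE} with (I) or (D).
\begin{itemize}
\item[(i)] Assume that
\begin{equation}\label{flux}
\int_\Sigma u_b\cdot n=0\quad\text{for every component $\Sigma$ of $\p\Omega$.}
\end{equation}
Then for all small $\e$ there is a solution with $\mathfrak F\ge0$ and $\nm{f^\e}_\infty\le\Lambda$, where $\Lambda$ is independent of $\e$.
\item[(ii)] Every sequence of solutions with $\e\to0$ and $\nm{f^\e}_\infty$ bounded has a subsequence such that $\nm{f^\e-f_0}_q\to0$ for all $q<\infty$. Here $f_0=Pf_0$ has constant $p$, and its $m$ is a bounded solution of \eqref{NSF} with $\lambda=1$. In case (I), $p=p_\infty$ and $f^\e\to\Phi(0)$ in $L^2(\gamma)$.
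\item[(iii)] If $\sup_\e\nm{g^\e}_\infty$, respectively $\nm{(u_w,\theta_w)}_{L^\infty}$, is small, then (i) holds without \eqref{flux}. The solution is unique in a small ball independent of $\e$, and the whole family converges.
\end{itemize}
\end{theorem}

\begin{remark}
Condition \eqref{flux} is Leray's classical hypothesis for the limit system. It is automatic for (D), and for (I) when $\p\Omega$ is connected. Thus Theorem \ref{T2} covers the lid-driven cavity at every fixed Reynolds number, and walls with temperature jumps.
\end{remark}

\begin{remark}
The bounds are in $L^\infty$, but the convergence is in $L^q$ and in the trace norm. We claim no rate and no $L^\infty$ expansion, and we do not treat the unsteady problem.
\end{remark}

\subsection{Notation and Convention}

We write $a\ls b$ if $a\le Cb$ with $C$ independent of $\e$, which is always small. In Sections 2 and 3, $C$ depends only on $\Omega$ and $L$. Let $\delta(x)=\operatorname{dist}(x,\p\Omega)$ and $\Omega_R(x)=\Omega\cap B_R(x)$. The following facts are standard \cite{CIP,Gl}. The operator $K$ is bounded and symmetric on $L^2_v$, $\nu\simeq1+|v|$, $\br{Lf,f}\simeq|f^\perp|_\nu^2$, $P\Gamma=0$, and
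\begin{equation}\label{grad}
|Kf(v)|\ls|f|_v,\qquad\nm{\nu Kf}_\infty\ls\nm f_\infty,\qquad\nm{\nu^{-1}\Gamma(f,h)}_\infty\ls\nm f_\infty\nm h_\infty.
\end{equation}
Let $\A=(v\otimes v-\frac13|v|^2I)\sm$ and $\B=\frac12v(|v|^2-5)\sm$. The functions $\hat\A=L^{-1}\A$ and $\hat\B=L^{-1}\B$ are orthogonal to $\ker L$ and decay faster than any power. For some $\kappa_1,\kappa_2>0$,
\begin{gather}
\langle\A_{ij},\hat\A_{kl}\rangle=\kappa_1\big(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac23\delta_{ij}\delta_{kl}\big),\qquad\langle\B_i,\hat\B_j\rangle=\kappa_2\delta_{ij},\label{kappa}\\
vPf=\A u+\B\theta+\big(pv+\tfrac13|v|^2u\big)\sm,\qquad\br{Pf,vPf}=2pu.\label{vP}
\end{gather}
Define $\sigma[S]=(\langle S,\hat\A\rangle,\langle S,\hat\B\rangle)$. Cauchy's inequality in the collision integral, and the identity $\Gamma(Pf,Pf)=\frac12L((Pf)^2/\sm)$, give
\begin{equation}\label{sig}
|\sigma[\Gamma(f,h)]|\ls|f|_v|h|_v,\qquad\sigma[\Gamma(Pf,Pf)]=\sigma_m:=\big(u\otimes u-\tfrac13|u|^2I,\ \tfrac52\theta u\big).
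\end{equation}

By the area formula, almost every line meets $\p\Omega$ in finitely many points, all transversally. Integration along chords therefore gives traces, Duhamel's formula and Green's identity as in smooth domains. Solutions are taken in
\[
\HH_2=\{f:\ \nu^{1/2}f,\ \nu^{-1/2}v\cdot\nabla f\in L^2,\ f|_\gamma\in L^2(\gamma)\}.
\]
Its subspace $\HH_\infty$ has norm $\nm f_\infty+\nm{\nu^{-1}v\cdot\nabla f}_\infty$. The trace of $f\in\HH_\infty$ is bounded by $\nm f_\infty$.

Proofs are written for the Boltzmann operator. For neutron transport, put $\mu=\nu=1$, $K=P$, $\B=\hat\B=v$, $\kappa_2=\frac13$, take $\Psi_0=\Theta$ in \eqref{psi}, and delete all terms containing $\rho,u,p,U,\pi,\A$. The only other change is noted in Lemma \ref{first}.

Section 2 constructs the test functions, and Section 3 proves the uniform estimates. Sections 4 and 5 prove Theorems \ref{T1} and \ref{T2}. Section 6, which is independent of Sections 2--5, treats the Milne problem.

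\section{Adjoint Expansion}

\subsection{Interior Problem}

For $F=(F',F_4)\in L^2(\Omega;\R^4)$, let $Y=(U,\Theta)\in H^1_0$ and $\pi\in L^2$, with $\int_\Omega\pi=0$, solve
\begin{equation}\label{dual}
-\kappa_1\Delta U+\nabla\pi=F',\qquad\nabla\cdot U=0,\qquad-\kappa_2\Delta\Theta=F_4.
\end{equation}
Put $Z=(\nabla Y,\pi)$. If instead $\nabla\cdot U=k$ and $\pi$ is not normalized, the energy estimate \cite{Ga} is
\begin{equation}\label{en}
\nm Z_2\ls\nm F_{6/5}+\nm k_2+\nm\pi_1.
\end{equation}
We use two known results for bounded Lipschitz domains in $\R^3$.
\begin{itemize}
\item[(E1)] Let $(Y,\pi)\in H^1\times L^2$ solve \eqref{dual} with $F=0$, $\int\pi=0$ and boundary value $Y|_{\p\Omega}\in H^1(\p\Omega)$. Let $Z^*$ be the nontangential maximal function of $Z$, of any fixed aperture. Then
\[
\nm{Z^*}_{L^2(\p\Omega)}+\big\|\delta^{1/2}\nabla Z\big\|_2\ls\nm Y_{H^1(\p\Omega)}.
\]
Moreover $Z$ has nontangential limits a.e., and the tangential part of the limit of $\nabla Y$ is the tangential gradient of $Y|_{\p\Omega}$.
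\item[(E2)] There is $q\in(\frac43,\frac32)$ such that the solution of \eqref{dual} with $Y\in H_0^1$ satisfies $\nm Z_q\ls\nm F_{W^{-1,q}}$.
\end{itemize}
For the Stokes system see \cite{FKV,BS}, and \cite{MW} for arbitrary topology. For the Laplacian see \cite{JK}.

\subsection{Inward Shift}

There are $\xi\in C_c^\infty(\R^3;\R^3)$ with $|\xi|\le1$, and $c_0,s_0>0$, such that
\begin{equation}\label{cone}
x+sv\in\Omega\qquad\text{if }x\in\bar\Omega,\ |v-\xi(x)|\le c_0,\ 0<s\le s_0.
\end{equation}
Indeed, take $\xi=\sum\chi_ie_i$, where $e_i$ are the upward directions of the charts and $\chi_i$ is a partition of unity near $\p\Omega$. There $sv$ is the sum of the displacements $s\chi_i(x)(e_i+v-\xi(x))$, each of which lies in the interior cone of its chart. In particular $\xi\cdot n\le-c_0$ a.e. For small $s_0$, the maps $T_sx=x+s\xi(x)$ are diffeomorphisms, and $\delta(T_sx)\ge c_0s$ on $\bar\Omega$.

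Put $Z_\e=Z\circ T_\e$. It lies in $H^1(\Omega)$ by interior regularity. For $A\subset\R^3$ and $W\in H^1_{\rm loc}(\Omega)$, define
\begin{align*}
N(A)&=\e^{1/2}\nm{(\nabla Z)\circ T_\e}_{L^2(\Omega\cap A)}+\e^{-1/2}\nm{Z_\e-Z}_{L^2(\Omega\cap A)}+\nm{Z_\e}_{L^2(\p\Omega\cap A)},\\
[W]&=\big\|\delta^{1/2}\nabla W\big\|_2+\sup_{0<s\le s_0}\nm{W\circ T_s}_{L^2(\p\Omega)}.
\end{align*}
We have
\begin{equation}\label{shift}
s\nm{(\nabla W)\circ T_s}_2^2\ls\int_{\{\delta\ge c_0s\}}s|\nabla W|^2\ls[W]^2,\qquad|W\circ T_\e-W|\le\int_0^\e|\nabla W|\circ T_s\,ds.
\end{equation}
Hence $N(A)\ls[W]$ whenever $W=Z$ near $\bigcup_{0\le s\le\e}T_s(A)$.

\begin{lemma}\label{loc}
Let $\chi$ be supported in a ball of radius $R\ls1$ that meets $\p\Omega$, with $|\nabla^i\chi|\ls R^{-i}$ for $i\le2$. Put $D=\Omega\cap\operatorname{supp}\chi$ and $Z^\chi=(\nabla(\chi Y),\chi\pi)$. Then
\begin{equation}\label{loc1}
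[Z^\chi]\ls R^{1/2}\nm F_{L^2(D)}+R^{-1/2}\nm Z_{L^2(D)}+R^{-3/2}\nm Y_{L^2(D)}.
\end{equation}
In particular $N(\R^3)\ls[Z]\ls\nm F_2$. For fixed $F$, the first two terms of $N(\R^3)$ tend to zero with $\e$, and $Z_\e$ converges in $L^2(\p\Omega)$ to a limit of the form $(\p_nY\otimes n,\pi)$ with $n\cdot\p_nU=0$.
\end{lemma}

\begin{proof}
Let $b$ be the right side of \eqref{loc1}. The pair $(\chi Y,\chi\pi)$ solves \eqref{dual} with a force $\tilde F$ and divergence $k=U\cdot\nabla\chi\in H_0^1$, where
\begin{equation}\label{cut}
|\tilde F|+|\nabla k|\ls\mathbf 1_D\big(|F|+R^{-1}|Z|+R^{-2}|Y|\big).
\end{equation}
Extend $\tilde F$ and $k$ by zero. Let $(Y_1,\pi_1)$ be the whole-space potential of $\tilde F$, with $\nabla\Delta^{-1}k$ added to the velocity and $\kappa_1k$ added to the pressure. Subtract a constant so that $\int_\Omega Y_1=0$. H\"older's inequality gives $\|(\tilde F,\nabla k)\|_{3/2}\ls R^{1/2}\|(\tilde F,\nabla k)\|_2\ls b$. By the Calder\'on--Zygmund and Sobolev inequalities,
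\[
R^{1/2}\nm{\nabla Z_1}_2+\nm{Z_1}_{W^{1,3/2}(\Omega)}\ls b.
\]
The trace operator maps $W^{1,3/2}(\Omega)$ into $L^2(\p\Omega)$. Hence $\nm{Y_1}_{H^1(\p\Omega)}+\sup_s\nm{Z_1\circ T_s}_{L^2(\p\Omega)}\ls b$.

The difference $(Y_2,\pi_2)=(\chi Y-Y_1,\chi\pi-\pi_1)$ solves the homogeneous system with boundary value $-Y_1$, and the mean of $\pi_2$ is $O(b)$. The curves $s\mapsto T_sy$ are nontangential, so (E1) gives $[Z_2]\ls b$. Since $Z^\chi=Z_1+Z_2$ is supported where $\delta\le2R$, \eqref{loc1} follows.

Now take $\chi=1$ on $\bar\Omega$ and use \eqref{en}. The middle term in the first chain of \eqref{shift} tends to zero with $s$ by dominated convergence, and so do the first two terms of $N(\R^3)$. The boundary limit exists by $Z_1\in H^1$ and (E1). Its form follows from $Y|_{\p\Omega}=0$ and $\operatorname{tr}\nabla U=0$.
\end{proof}

Let $\sigma\in L^2(\Omega)$ and $m_b\in L^2(\p\Omega)$, with $\int u_b\cdot n=0$. By Lemma \ref{loc} there is a unique $m\in L^2(\Omega)$, depending continuously on $(\sigma,m_b)$, such that
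\begin{equation}\label{vw}
\int_\Omega m\cdot F=\int_\Omega\sigma:\nabla Y-\int_{\p\Omega}\Big(u_b\cdot(\kappa_1\p_nU-\pi n)+\kappa_2\theta_b\,\p_n\Theta\Big)\quad\text{for all }F\in L^2.
\end{equation}
We say that $m$ solves \eqref{NSF} if \eqref{vw} holds with $\sigma=\lambda\sigma_m$. Compactly supported $(Y,\pi)$ give the equations in the sense of distributions. The choice $Y=0$ gives
\begin{equation}\label{div}
\int_\Omega u\cdot\nabla\phi=\int_{\p\Omega}\phi\,u_b\cdot n\qquad\text{for }\phi\in H^1(\Omega).
\end{equation}

\subsection{Green Function Estimate}

Fix $x_0\in\bar\Omega$ and $4\e\le r\le1$. Put $R_j=2^jr$, $A_0=B_r(x_0)$ and $A_j=B_{R_j}(x_0)\setminus B_{R_{j-1}}(x_0)$ for $j\ge1$. Only indices with $R_j\ls1$ matter.

\begin{lemma}\label{green}
If $F$ is supported in $B_{2r}(x_0)$ and $\nm F_2\le r^{-3/2}$, then $\nm{Z_\e}_{4/3}+\sum_jR_jN(A_j)\ls1$.
\end{lemma}

\begin{proof}
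Let $d=r+\delta(x_0)$ and $\beta=3/q-2>0$, with $q$ from (E2). Put $A_j^*=\bigcup_{|i-j|\le1}A_i$. Its interior contains $T_sA_j$ for $s\le\e$.

\step{Step 1: Decay.} We have $\nm F_1\ls1$. For $\phi\in W_0^{1,q'}$, Morrey's inequality gives $|\phi|\ls\delta^\beta\nm{\nabla\phi}_{q'}$. Thus $\nm F_{W^{-1,q}}\ls d^\beta$. By (E2) and Sobolev's inequality,
\begin{equation}\label{g1}
\nm Z_q+\nm Y_{3q/(3-q)}\ls d^\beta.
\end{equation}
This bounds $\nm{Z_\e}_{4/3}$. We claim that
\begin{equation}\label{g2}
\nm Z_{L^2(\Omega\cap A_j)}+R_j^{-1}\nm Y_{L^2(\Omega\cap A_j)}\ls R_j^{-1/2}(d/R_j)^\beta.
\end{equation}
For $Y$ this is H\"older's inequality. For $Z$, apply \eqref{en} to $(\chi Y,\chi\pi)$, where $\chi=1$ on $A_j$ and $\chi$ is supported in $A_j^*$. By \eqref{cut}, \eqref{g1} and H\"older's inequality, the terms containing $Z$ or $Y$ are $O(R_j^{-1/2-\beta}d^\beta)$. The term containing $F$ occurs only for $j\le2$, and $\nm F_{6/5}\ls r^{-1/2}$. This proves \eqref{g2}.

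\step{Step 2: Boundary scales, $R_j>\delta(x_0)/4$.} Apply Lemma \ref{loc} with $\chi=1$ on $A_j^*$ and $\chi$ supported in $\bigcup_{|i-j|\le2}A_i$. The term containing $F$ occurs only for $j\le3$. By \eqref{g2}, $R_jN(A_j)\ls(d/R_j)^\beta$. These terms have a bounded sum because $R_j\gtrsim d$.

\step{Step 3: Interior scales, $R_j\le\delta(x_0)/4$.} In this case $d\simeq\delta(x_0)$. Let $Z_1$ come from the whole-space potential of $F$. Its kernel is homogeneous of degree $-2$, so $\nm{Z_1}_{L^q(B_d(x_0))}\ls d^\beta$. Also $\nm{\nabla Z_1}_{L^2(A_j^*)}\ls R_j^{-3/2}$, by the Calder\'on--Zygmund inequality for $j\le3$ and by the kernel bound for $j>3$.

The difference $Z-Z_1$ is biharmonic in $B_{\delta(x_0)}(x_0)$. By \eqref{g1}, its gradient is $O(d^{\beta-1-3/q})=O(d^{-3})$ on the ball of half that radius. Thus $\nm{\nabla Z}_{L^2(A_j^*)}\ls R_j^{-3/2}$. The second inequality of \eqref{shift} now gives $R_jN(A_j)\ls(\e/R_j)^{1/2}$, which also has a bounded sum.
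\end{proof}

\subsection{Weak Formulation}

For $W=(G,H,\varpi)\in\R^{3\times3}\times\R^3\times\R$, put $\Psi(W)=\hat\A:G+\hat\B\cdot H-\varpi\sm$. Our test function is
\begin{equation}\label{psi}
\psi=\e^{-1}\Psi_0+\Psi(Z_\e),\qquad\Psi_0=\Big(U\cdot v+\Theta\,\frac{|v|^2-5}2\Big)\sm.
\end{equation}

\begin{lemma}\label{weak}
Let $f\in\HH_2$ and $S=v\cdot\nabla f+\e^{-1}Lf$. Then
\begin{gather}
\int_\Omega m\cdot(F\circ T_\e)=\int_\Omega\br{S,\psi}-\int_{\p\Omega}\br{v_nf,\Psi(Z_\e)}+\mathcal R,\label{id}\\
|\mathcal R|\ls\int_\Omega\big(|f^\perp|_v+\e|m|\big)\,|\nabla Z|\circ T_\e+\e^{-1}\int_\Omega|f^\perp|_v\,|Z_\e-Z|.\nonumber
\end{gather}
If $PS=0$, then $\br{S,\psi}=\sigma[S]:(\nabla Y)\circ T_\e$.
\end{lemma}

\begin{proof}
We have $\Psi_0=0$ on $\p\Omega$. Since $\nabla\cdot U=0$, also $v\cdot\nabla\Psi_0=L\Psi(Z)$. Green's identity gives
\[
\int_\Omega\br{S,\psi}=\int_{\p\Omega}\br{v_nf,\Psi(Z_\e)}+\e^{-1}\int_\Omega\br{f^\perp,L\Psi(Z_\e-Z)}-\int_\Omega\br{f,v\cdot\nabla\Psi(Z_\e)}.
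\]
By \eqref{kappa} and \eqref{vP}, $-\br{Pf,v\cdot\nabla\Psi(W)}=m\cdot\mathcal DW$, where
\[
\mathcal DW=\Big(-\kappa_1\nabla\cdot\big(G+G^T-\tfrac23(\operatorname{tr}G)I\big)+\nabla\varpi,\ -\kappa_2\nabla\cdot H\Big).
\]
Since $\mathcal DZ=F$, the chain rule gives $|\mathcal DZ_\e-F\circ T_\e|\ls\e|\nabla Z|\circ T_\e$. This proves \eqref{id}.
\end{proof}

\section{Uniform Estimate}

Let $\alpha\in\{0,1\}$ and $z[f]=\sqrt{2\pi}\int_{v_n>0}f\sm\,v_n\,dv$. In this section we study
\begin{equation}\label{lin}
v\cdot\nabla f+\e^{-1}Lf=S,\qquad f=\alpha z[f]\sm+g\ \text{ on }\gamma_-.
\end{equation}
We call the problem \emph{admissible} if $PS=0$ and, when $\alpha=1$, if also $\int_{v_n<0}g\sm\,v_n\,dv=0$ a.e.\ and $f$ is normalized by $\int_\Omega\rho=0$. Let $\bar p$ be the mean of $p$. Define
\[
\E(A)^2=\int_{\p\Omega\cap A}\int\big|f-\alpha z[f]\sm\big|^2|v_n|\,dv\,dS+\frac1\e\int_{\Omega\cap A}|f^\perp|_\nu^2,\qquad X_r^2=\sup_{x\in\bar\Omega}\frac1{r^3}\int_{\Omega_r(x)}|f|_\nu^2,
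\]
and $\E=\E(\R^3)$. Since $\langle v\sm,\Psi(W)\rangle=0$, we may subtract $\alpha z[f]\sm$ from $f$ in the boundary term of \eqref{id}. Hence, for any partition $\{A_j\}$ of $\R^3$,
\begin{equation}\label{key}
\Big|\int_\Omega m\cdot(F\circ T_\e)-\int_\Omega\br{S,\psi}\Big|\ls\sum_j\Big(\E(A_j)+\e^{1/2}\nm m_{L^2(\Omega\cap A_j)}\Big)N(A_j).
\end{equation}
Any $F_0\in L^2(\Omega)$ equals $F\circ T_\e$ for some $F$ with $\nm F_2\ls\nm{F_0}_2$: take $F=F_0\circ T_\e^{-1}$ on $T_\e\Omega$, and zero elsewhere.

\subsection{$L^2$ Estimate}

\begin{lemma}\label{L2}
Every solution $f\in\HH_2$ of \eqref{lin} satisfies
\begin{equation}\label{crude}
\big\|\nu^{1/2}f\big\|_2\ls\E+\e^{-1}\big\|\nu^{-1/2}S\big\|_2+|\bar p|.
\end{equation}
If the problem is admissible, then
\begin{equation}\label{l2}
\E\ls\nm g_{L^2(\gamma_-)}+\e^{1/2}\big\|\nu^{-1/2}S\big\|_2,\qquad\nm{p-\bar p}_2\ls\e^{1/2}\E,\qquad\nm f_2\ls\E+\nm{\sigma[S]}_2.
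\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: Kernel estimate.} Use \eqref{key} with $F\circ T_\e=m$ and the trivial partition. Since $N(\R^3)\ls\nm m_2$, the term $\e^{1/2}\nm m_2^2$ is absorbed. We get $\nm m_2\ls\E+\e^{-1}\|\nu^{-1/2}S\|_2$ in general, and $\nm m_2\ls\E+\nm{\sigma[S]}_2$ if $PS=0$.

\step{Step 2: Pressure estimate.} The momentum balance is
\begin{equation}\label{mom}
\nabla p+\nabla\cdot\br{\A,f^\perp}=\br{S,v\sm}.
\end{equation}
The inequality $\nm{p-\bar p}_2\ls\nm{\nabla p}_{H^{-1}}$ \cite[Chapter III]{Ga} gives \eqref{crude} and the second bound in \eqref{l2}. Suppose the problem is admissible. If $\alpha=1$, then $\bar p$ is the mean of $\theta$. If $\alpha=0$, the test function $(v\cdot x)\sm$ gives $3\int_\Omega p=\int_{\p\Omega}\langle v_nf,(v\cdot x)\sm\rangle=O(\E)$. The third bound follows.

\step{Step 3: Energy estimate.} For admissible data, a.e.\ on $\p\Omega$,
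\[
\br{v_nf,f}=\int_{v_n>0}\big|f-\alpha z[f]\sm\big|^2v_n\,dv-\int_{v_n<0}g^2|v_n|\,dv.
\]
Test \eqref{lin} with $\chi(x)^2f$, where $\chi=1$ on $A$. Since $\br{S,f}=\langle S,f^\perp\rangle$, we obtain
\begin{equation}\label{le}
\E(A)^2\ls\nm{\chi g}^2_{L^2(\gamma_-)}+\e\big\|\chi\nu^{-1/2}S\big\|_2^2+\int_\Omega|\chi\nabla\chi|\,|\br{f,vf}|.
\end{equation}
The choice $\chi=1$ gives the first bound.
\end{proof}

\subsection{$L^\infty$ Estimate -- First Round}

For $0\le\tau\le1$, let $\mathcal L_\tau f=\big(v\cdot\nabla f+\e^{-1}(\nu-\tau K)f,\ f|_{\gamma_-}-\tau\alpha z[f]\sm\big)$.

\begin{lemma}\label{first}
If $f\in\HH_\infty$ and $\mathcal L_\tau f=(S,g)$, then $\nm f_\infty\ls\nm g_\infty+\e\nm{\nu^{-1}S}_\infty+X_\e$.
\end{lemma}

\begin{proof}
\emph{Step 1: Mild formulation.} Put $b=\nm g_\infty+\e\nm{\nu^{-1}S}_\infty$ and $\zeta=\alpha\nm{z[f]}_{L^\infty}$. Let $t_b(x,v)$ be the backward exit time. Almost everywhere in $\Omega\times\R^3$ and on $\gamma_+$,
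\begin{equation}\label{mild}
|f(x,v)|\le e^{-\nu t_b/\e}\zeta\sm+\frac{b}{(1+|v|)^3}+I(x,v),\qquad I=\int_0^{t_b/\e}e^{-\nu s}|Kf|(x-\e sv,v)\,ds.
\end{equation}
Let $J=\sup_{x\in\bar\Omega}\int I\mu^{1/4}dv$, and bound $|Kf|$ by $C|f|_v$, extended by zero. For $0<\eta<1$, the region where $s\le\eta$ or $|v|\ge1/\eta$ contributes $O(\eta\nm f_\infty)$. For $s>\eta$, the integral over $|v|<1/\eta$ is at most $C\eta^{-3}$ times the average of $|f|_v$ on a ball of radius $\e s/\eta\ge\e$. Therefore
\begin{equation}\label{J}
J\le C\eta\nm f_\infty+C_\eta X_\e.
\end{equation}
For neutron transport, use $(s,v)$ as polar coordinates to get the same bound.

\step{Step 2: Boundary term.} Let $\alpha=1$ and $x\in\p\Omega$. By \eqref{cone}, the velocities with $|v+\xi(x)|\le c_0/2$ satisfy $v_n\ge c_0/2$ and $t_b\ge s_0$. Hence $\sqrt{2\pi}\int_{v_n>0}e^{-\nu t_b/\e}\mu v_n\,dv\le1-c$ for a fixed $c>0$. Inserting \eqref{mild} into $z[f]$ gives $\zeta\le(1-c)\zeta+C(b+J)$. Thus $\zeta\ls b+J$.

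\step{Step 3: Synthesis.} Let $J'=\operatorname{ess\,sup}_x\int|f|\mu^{1/4}dv$. By \eqref{mild}, $J'\ls b+J$ and $\nm f_\infty\ls b+J+\nm{Kf}_\infty$. Truncating large velocities and interpolating gives $|f|_v\le\eta\nm f_\infty+C_\eta J'$ for every $\eta>0$. Use the first bound of \eqref{grad} for bounded $v$, and the second for large $v$. This gives $\nm{Kf}_\infty\le\eta\nm f_\infty+C_\eta J'$. Hence $\nm f_\infty\ls b+J$, and \eqref{J} completes the proof.
\end{proof}

\subsection{Morrey Estimate and $L^\infty$ Estimate -- Second Round}

\begin{theorem}\label{LI}
If the data are admissible and $\nm g_\infty+\nm{\nu^{-1}S}_\infty<\infty$, then \eqref{lin} has a unique solution $f\in\HH_\infty$, and
\begin{equation}\label{li}
\nm f_\infty\ls\dd:=\nm g_\infty+\nm{\sigma[S]}_4+\e^{1/2}\nm{\nu^{-1}S}_\infty.
\end{equation}
\end{theorem}

\begin{proof}
\emph{Step 1: Well-posedness.} In this step $\e$ is fixed. Let $\mathcal L_\tau f=(S,g)$ for arbitrary $f\in\HH_\infty$, and put $b=\nm g_\infty+\nm{\nu^{-1}S}_\infty$. Since $\nu-\tau K=(1-\tau)\nu+\tau L$, testing with $f$ gives $\|\nu^{1/2}f\|_2^2\le C_\tau b\nm f_\infty$ for $\tau<1$, and $\E^2\le Cb\nm f_\infty$ for $\tau=1$. By \eqref{crude} and Lemma \ref{first},
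\[
\nm f_{\HH_\infty}\le C_{\e,\tau}(b+|\bar p|)\qquad\text{for every }\tau\in[0,1].
\]
So each $\mathcal L_\tau$ is semi-Fredholm, and the index is independent of $\tau$ \cite[IV.5]{Ka}. The index is zero because $\mathcal L_0$ is inverted along chords. By \eqref{l2}, $\ker\mathcal L_1$ is trivial if $\alpha=0$, and is spanned by $\sm$ if $\alpha=1$. In the second case the range has codimension one. It is therefore given by the necessary condition $\int_\Omega\langle S,\sm\rangle+\int_{\gamma_-}g\sm=0$, which admissible data satisfy.

We turn to \eqref{li}. By \eqref{l2}, $|\bar p|\ls\dd$. After subtracting $\bar p\sm$ from $f$ we may assume $\bar p=0$; the normalization of $\rho$ is not used again. Let $r=M\e\le1$, with $M\ge4$ to be chosen. Put
\[
X=X_r,\qquad E=\sup_{x\in\bar\Omega,\ R\ge r}R^{-1}\E(B_R(x)).
\]
In Steps 2--4 the constants are independent of $M$. By covering, $\int_{\Omega_R(x)}|f|_\nu^2\ls R^3X^2$ for $R\ge r$.

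\step{Step 2: Local pressure estimate.} For small $R$, there is a set between $\Omega_R(x)$ and $\Omega_{CR}(x)$ that is star-shaped with respect to a ball of radius $cR$. It is a ball or a piece of a chart. On such sets the inequality used after \eqref{mom} has a uniform constant \cite[Chapter III]{Ga}. For $R\gtrsim1$ we use $\Omega$ itself. So the mean $p_R$ of $p$ on $\Omega_R(x)$ satisfies
\[
\nm{p-p_R}_{L^2(\Omega_R(x))}\ls\big\|f^\perp\big\|_{L^2(\Omega_{CR}(x))}\ls\e^{1/2}RE\qquad\text{for }R\ge r.
\]
Hence $|p_R-p_{2R}|\ls(\e/R)^{1/2}E$. Since $p_R=0$ for $R>\operatorname{diam}\Omega$, summing over dyadic radii gives
\begin{equation}\label{pm}
\nm p_{L^2(\Omega_R(x))}\ls\e^{1/2}RE.
\end{equation}

\step{Step 3: Local energy estimate.} By \eqref{vP}, $|\br{f,vf}|\ls|f|_\nu(|p|+|f^\perp|_\nu)$. Apply \eqref{le} with $A=B_R(x)$ and $\chi$ supported in $B_{2R}(x)$. Using \eqref{pm}, we get
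\[
\E(B_R(x))^2\ls R^2\dd^2+R^{-1}\cdot R^{3/2}X\cdot\e^{1/2}RE\le R^2\big(\dd^2+M^{-1/2}XE\big).
\]
Therefore $E\ls\dd+M^{-1/2}X$.

\step{Step 4: Local kernel estimate.} Fix $x_0\in\bar\Omega$. Let $F\circ T_\e$ be the multiple of $m\mathbf 1_{B_r(x_0)}$ with $L^2$ norm $r^{-3/2}$. Then $F$ is supported in $B_{2r}(x_0)$. On the annuli $A_j$, the bracket in \eqref{key} is at most $CR_j(E+\e^{1/2}X)$. Lemma \ref{green} gives
\[
r^{-3/2}\nm m_{L^2(\Omega_r(x_0))}\ls\nm{\sigma[S]}_4+E+\e^{1/2}X.
\]
By \eqref{pm} and the definition of $E$, the functions $p$ and $f^\perp$ contribute $O(M^{-1/2}E)$ to $X$. Thus $X\ls\dd+E+\e^{1/2}X$.

\step{Step 5: Synthesis.} We have shown $X\ls\dd+(M^{-1/2}+\e^{1/2})X$. Fix $M$ large, and then take $\e$ small. We obtain $X_\e\le M^{3/2}X\ls\dd$, and Lemma \ref{first} gives \eqref{li}.
\end{proof}

\section{Diffusive Limit}

\subsection{Analysis of Boundary Layer and Interior Solution}

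\begin{lemma}\label{lim}
Let $f^\e$ solve admissible problems \eqref{lin} along a sequence $\e\to0$. Assume that $\nm{g^\e}_\infty+\nm{\nu^{-1}S^\e}_\infty$ is bounded and that $g^\e\to g$ in $L^2(\gamma_-)$. If $\alpha=1$, assume that
\begin{equation}\label{wall}
g=\big(u_w\cdot v+\tfrac12\theta_w(|v|^2-4)\big)\sm,\qquad u_w\cdot n=0.
\end{equation}
Then, along a subsequence, $\sigma[S^\e]\rightharpoonup\sigma$ and $\nm{f^\e-f_0}_q\to0$ for all $q<\infty$. The limit $f_0=Pf_0$ is bounded, has constant $p$, and satisfies \eqref{vw}. If $\alpha=0$, then $g$ has a Knudsen layer $\Phi$, $p=p_\infty$, and $f^\e\to\Phi(0)$ in $L^2(\gamma)$.
\end{lemma}

\begin{proof}
By \eqref{l2} and \eqref{li},
\begin{equation}\label{bd}
\nm{f^\e}_\infty\ls1,\qquad\int_\Omega\big(|(f^\e)^\perp|_\nu^2+|p^\e-\bar p^\e|^2\big)\ls\e.
\end{equation}
Pass to a subsequence such that $\bar p^\e\to p_0$, $\sigma[S^\e]\rightharpoonup\sigma$ weakly-$*$, and $f^\e|_\gamma\rightharpoonup f_*$ in $L^2(\gamma)$.

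\step{Step 1: Compactness.} For $\zeta=(\zeta',\zeta_4)\in C_c^\infty(\Omega;\R^4)$, the functions
\[
U=\kappa_1^{-1}\operatorname{curl}\operatorname{curl}\zeta',\qquad\pi=\Delta\nabla\cdot\zeta',\qquad\Theta=-\kappa_2^{-1}\Delta\zeta_4
\]
solve \eqref{dual} with $F=\Delta^2\zeta$. The proof of Lemma \ref{weak}, with $Z$ in place of $Z_\e$, gives
\[
\int_\Omega m^\e\cdot\Delta^2\zeta=\int_\Omega\sigma[S^\e]:\nabla Y+\int_\Omega\br{(f^\e)^\perp,v\cdot\nabla\Psi(Z)}.
\]
So $\Delta^2m^\e$ is the sum of a bounded sequence in $H^{-3}$ and a sequence tending to zero in $H^{-4}$. For $\chi\in C_c^\infty(\Omega)$, it follows that $(1+\Delta^2)(\chi m^\e)$ is precompact in $H^{-4}(\R^3)$. Hence $\chi m^\e$ is precompact in $L^2$. With \eqref{bd}, this gives the convergence to $f_0$, and $p=p_0$.

\step{Step 2: Boundary layer.} In a chart where $\Omega=\{x_3>\varphi(x')\}$, put
\[
\Phi^\e(x',s,v)=f^\e(x',\varphi(x')+\e s,v),\qquad\ell=\sqrt{1+|\nabla\varphi|^2},\qquad a=v_3-v'\cdot\nabla\varphi=-\ell v_n.
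\]
Let $\zeta(x',s,v)$ be smooth with compact support in the chart, where $s=0$ is allowed. Test \eqref{lin} with the Lipschitz function $\zeta(x',(x_3-\varphi(x'))/\e,v)$. Since $dx=\e\,dx'ds$ and $dS=\ell\,dx'$,
\[
-\iint af^\e\zeta|_{s=0}\,dx'dv+\iiint\Phi^\e\,(-a\,\p_s\zeta+L\zeta)\,dx'ds\,dv=O(\e).
\]
Let $\Phi$ be a weak-$*$ limit of $\Phi^\e$, and put $\eta=s/\ell$, so that $dx'ds=dS\,d\eta$. For a.e.\ boundary point, $\Phi$ solves the equation in \eqref{milne} with $\Phi(0)=f_*$. By \eqref{bd}, $|\Phi^\perp|_\nu$ and $p[\Phi]-p_0$ belong to $L^2(dS\,d\eta)$. Thus $\Phi$ is a Milne solution with $p_\infty=p_0$. By Lemma \ref{Milne} it is determined by $\Phi(0)$, so it does not depend on the chart.

If $\alpha=0$, mass conservation gives $\int_{\p\Omega}\langle v_nf_*,\sm\rangle=0$. By \eqref{cons}, $\Phi$ is a Knudsen layer for $g$. If $\alpha=1$, regard \eqref{wall} as an element of $\ker L$. Then $\Phi-g-z[f_*]\sm$ is a Milne solution with zero incoming data and zero mass flux, so it vanishes by Lemma \ref{Milne}. In both cases $(u_\infty,\theta_\infty)=m_b$.

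\step{Step 3: Interior solution.} Fix $F$ and let $\e\to0$ in \eqref{id}. We have $F\circ T_\e\to F$ and $Z_\e\to Z$ in $L^2(\Omega)$. By Lemma \ref{loc} and \eqref{bd}, $\mathcal R\to0$ and the boundary integral tends to
\[
\int_{\p\Omega}\big\langle v_n\Phi(0),\ \p_nU\cdot\hat\A n+\p_n\Theta\,\hat\B\cdot n-\pi\sm\big\rangle.
\]
Since $\p_nU$ is tangential, \eqref{cons} shows that this is the boundary integral in \eqref{vw}.

\step{Step 4: Traces.} Let $\alpha=0$. The energy identity and \eqref{bd} give
\[
\nm{f^\e}^2_{L^2(\gamma_+)}+\frac2\e\int_\Omega\br{Lf^\e,f^\e}\to\nm g^2_{L^2(\gamma_-)}.
\]
By a partition of unity and weak lower semicontinuity, the lower limit of the second term is at least $2\iint\br{L\Phi,\Phi}\,d\eta\,dS$. Comparing with \eqref{me2}, we get $\limsup\nm{f^\e}_{L^2(\gamma_+)}\le\nm{f_*}_{L^2(\gamma_+)}$. So the weak convergence of the traces is strong.
\end{proof}

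\subsection{Proof of Theorem \ref{T1}}

If $\nm g_\infty<\infty$, apply Lemma \ref{L2}, Theorem \ref{LI} and Lemma \ref{lim} with $S=0$ and $\alpha=0$. The Knudsen layer is unique by Lemma \ref{Kn}, and so is the solution of \eqref{vw}. Hence the whole family converges.

Such data are dense in $L^2(\gamma_-)$. For fixed $\e$, \eqref{l2} and the equation control the $\HH_2$ norm of $f^\e$ by $\nm g_{L^2(\gamma_-)}$. This gives existence and uniqueness for all $g$. The linear maps $g\mapsto(f^\e,f^\e|_\gamma)$ are bounded into $L^2\times L^2(\gamma)$ uniformly in $\e$. The map $g\mapsto(f_0,\Phi(0))$ is defined and bounded by Lemma \ref{Kn} and \eqref{vw}. The convergence therefore extends by density.\qed

\section{Hydrodynamic Limit}

\subsection{Analysis of Fluid System}

The next lemma is the Leray--Hopf argument \cite{Ga}, adapted to rough data.

\begin{lemma}\label{hopf}
Let $m_b$ be as in Theorem \ref{T2}, and assume \eqref{flux}. There is $C_0$ such that $\nm m_6\le C_0$ for every $\lambda\in[0,1]$ and every bounded solution $m$ of \eqref{NSF} with boundary value $\lambda m_b$.
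\end{lemma}

\begin{proof}
Let $m_0=(u_0,\theta_0)$ solve \eqref{vw} with $\sigma=0$ and boundary value $m_b$. It is smooth in $\Omega$, and it is bounded by Lemma \ref{lim}.

Take a ball $B\supset\bar\Omega$. The functional $\phi\mapsto-\int_{\p\Omega}\phi\,u_b\cdot n$ is bounded on $W^{1,4/3}(B\setminus\bar\Omega)$, and by \eqref{flux} it vanishes on locally constant functions. By Poincar\'e's inequality and the Hahn--Banach theorem, it equals $\int u_1\cdot\nabla\phi$ for some $u_1\in L^4(B\setminus\bar\Omega)$. By \eqref{div}, $u_0$ and $u_1$ together form a compactly supported solenoidal field in $L^4(\R^3)$. The Biot--Savart law gives $u_0=\operatorname{curl}\mathbf w$ with $\mathbf w\in W^{1,4}(\Omega)\subset L^\infty$.

Given $\eta>0$, take Hopf's cutoff $\chi$. It equals one near $\p\Omega$, is supported in $\{\delta\le\eta\}$, and satisfies $|\nabla\chi|\le\eta/\delta$. The field $a=\operatorname{curl}(\chi\mathbf w)$ is bounded and solenoidal, with $|a|\ls\eta/\delta$. Also $u_0-a=(1-\chi)u_0-\nabla\chi\times\mathbf w\in H_0^1$.

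By uniqueness in \eqref{vw}, $m-\lambda m_0$ is the $H_0^1$ solution of \eqref{dual} with force $-\lambda\nabla\cdot\sigma_m$. Test its velocity equation with $\omega=u-\lambda a\in H_0^1$. Since $\int\omega\cdot(u\cdot\nabla)\omega=0$, Hardy's inequality gives
\[
\kappa_1\nm{\nabla\omega}_2^2\le\kappa_1\nm{\nabla(u_0-a)}_2\nm{\nabla\omega}_2+\int_\Omega|a|(|a|+|\omega|)|\nabla\omega|\le C_\eta\nm{\nabla\omega}_2+C\eta\nm{\nabla\omega}_2^2.
\]
For a fixed small $\eta$, this bounds $\nm u_6$. Testing the temperature equation with $\theta-\lambda\theta_0$ gives $\nm{\nabla(\theta-\lambda\theta_0)}_2\ls\nm{\theta_0}_{L^\infty}\nm u_2$. This bounds $\nm\theta_6$.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

\emph{Step 1: Formulation.} In case (I) put $\alpha=0$. In case (D) put $\alpha=1$, and define $g^\e$ by $M_w=\sqrt{2\pi}(\mu+\e\sm g^\e)$. Then $g^\e$ has zero incoming flux, and it converges in $\nm\cdot_\infty$ to \eqref{wall}. Both boundary conditions read
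\[
f=\alpha z[f]\,(\sm+\e g^\e)+g^\e\quad\text{on }\gamma_-.
\]
The term $\alpha\e z[f]g^\e$ is admissible and is $O(\e\nm f_\infty)$. So Lemma \ref{lim} and \eqref{sig} prove (ii).

Let $\mathcal S_\e(h,S)$ solve \eqref{lin} with the boundary condition $f=\alpha z[f](\sm+\e g^\e)+h$. By a Neumann series it is well defined for admissible $(h,S)$, and it satisfies \eqref{li}. Define
\[
\tilde f=\max(f,-\sm/\e),\qquad\mathcal Tf=\mathcal S_\e\big(g^\e,\Gamma(\tilde f,\tilde f)\big).
\]
The truncation is pointwise $1$-Lipschitz, and $|\tilde f|\le|f|$.

\step{Step 2: Nonnegativity.} We show that every fixed point of $\mathcal T$ solves \eqref{BE} with $\mathfrak F\ge0$. The argument is due to Arkeryd and Nouri, in the form given in \cite[Section 6]{EGM}. Assume that $\e\nm f_\infty$ is small, as it is below. Then $1+\e z[f]>0$, so $\mathfrak F\ge0$ on $\gamma_-$ in both cases. Thus $h=\tilde f-f\ge0$ lies in $\HH_\infty$ and vanishes on $\gamma_-$. With $\mathfrak F_+=\max(\mathfrak F,0)=\mu+\e\sm\tilde f$, the equation is
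\[
v\cdot\nabla f=\e^{-1}Lh+\e^{-2}\mu^{-1/2}Q(\mathfrak F_+,\mathfrak F_+).
\]
Where $h>0$, the loss term of $Q$ vanishes and $v\cdot\nabla h=-v\cdot\nabla f$. So $v\cdot\nabla h+\e^{-1}Lh\le0$ there. Multiplying by $h$ and integrating gives $Lh=0$. Then $v\cdot\nabla h\le0$ a.e., and hence $h=0$.

\step{Step 3: Small data.} By \eqref{grad} and \eqref{li}, $\mathcal T$ is a contraction of a small ball independent of $\e$. The same estimate without truncation gives uniqueness in that ball. By \eqref{vw}, two limits satisfy $\nm{m-m'}_2\ls\nm{\sigma_m-\sigma_{m'}}_2$. Both are small in $L^\infty$, so they coincide. This proves (iii).

\step{Step 4: Contraction modulo finite rank.} Let $\Pi_Nf$ be the function obtained by averaging $Pf$ over the cells cut out of $\Omega$ by a cubic grid of mesh $1/N$. This operator has finite rank. It is bounded in $\nm\cdot_4$ and $\nm\cdot_\infty$, uniformly in $N$. For every $\eta>0$ there is $N$ such that
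\begin{equation}\label{fr}
\nm{(1-\Pi_N)\mathcal S_\e(0,S)}_4\le\eta\nm{\nu^{-1}S}_\infty\qquad\text{if }\e\le1/N\text{ and }PS=0.
\end{equation}
Otherwise there are counterexamples $f_N=\mathcal S_{\e_N}(0,S_N)$ with $\e_N\le1/N$ and $\nm{\nu^{-1}S_N}_\infty=1$. By Lemma \ref{lim}, a subsequence converges in $\nm\cdot_4$ to some $f_0=Pf_0$. Then $(1-\Pi_N)f_N\to0$, which is a contradiction.

Fix $\Lambda>0$ and let $\mathcal K=\{\nm f_\infty\le\Lambda\}$. For $f,f'\in\mathcal K$, put $D=(1-\Pi_N)(\mathcal Tf-\mathcal Tf')$. By \eqref{grad}, \eqref{sig}, \eqref{li} and \eqref{fr},
\[
\nm D_\infty\le C_\Lambda\big(\nm{f-f'}_4+\e^{1/2}\nm{f-f'}_\infty\big),\qquad\nm D_4\le\eta C_\Lambda\nm{f-f'}_\infty.
\]
For small $\eta$ and $\e$, the map $(1-\Pi_N)\mathcal T$ is therefore a $\frac12$-contraction on $\mathcal K$ in the equivalent norm $\nm\cdot_\infty+4C_\Lambda\nm\cdot_4$. The map $\Pi_N\mathcal T$ is compact. So $\mathcal T$ reduces the measure of noncompactness by at least one half. The radial retraction onto $\mathcal K$ does not increase this measure, since it maps a set $V$ into the convex hull of $V\cup\{0\}$. Darbo's theorem \cite[\S9]{De}, applied to the composition, gives $f^\e\in\mathcal K$ and $\lambda_\e\in(0,1]$ with
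\[
f^\e=\lambda_\e\mathcal Tf^\e,\qquad\text{and}\qquad\nm{f^\e}_\infty=\Lambda\ \text{ if }\lambda_\e<1.
\]

\step{Step 5: Synthesis.} Suppose that $\lambda_\e<1$ along a sequence $\e\to0$. Pass to a subsequence such that $\lambda_\e\to\lambda$ and, by Lemma \ref{lim}, $f^\e\to f_0$. Then also $\tilde f^\e\to f_0$ in every $\nm\cdot_q$, $q<\infty$. By \eqref{sig}, the limit solves \eqref{NSF} with boundary value $\lambda m_b$. Its constant $p$ is $\lambda p_\infty$ in case (I), and the mean of $\theta$ in case (D). Lemma \ref{hopf} bounds $\nm{f_0}_6$ independently of $\Lambda$. Letting $\e\to0$ in \eqref{li}, we find
\[
\Lambda\le C\big(1+\nm{f_0}_8^2\big)\le C\big(1+\nm{f_0}_6^{3/2}\Lambda^{1/2}\big)\le C\big(1+\Lambda^{1/2}\big),
\]
with $C$ independent of $\Lambda$. This is false for large $\Lambda$. For such $\Lambda$ we have $\lambda_\e=1$ for all small $\e$, and Step 2 proves (i).\qed

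\section{Milne Problem}

The well-posedness of the hard-sphere Milne problem is due to Bardos, Caflisch and Nicolaenko \cite{BCN}. We need only its classical conservation laws, which we verify in the class \eqref{milne}.

\begin{lemma}\label{Milne}
For every Milne solution there is a unique $\Phi_\infty\in\ker L$ with $\int_0^\infty|\Phi-\Phi_\infty|_\nu^2\ls\int_0^\infty|\Phi^\perp|_\nu^2$. For every vector $t\perp n$,
\begin{equation}\label{cons}
\begin{aligned}
\br{v_n\Phi(0),\sm}&=u_\infty\cdot n,&\qquad\langle v_n\Phi(0),t\cdot\hat\A n\rangle&=\kappa_1u_\infty\cdot t,\\
\br{v_n\Phi(0),v_n\sm}&=p_\infty,&\langle v_n\Phi(0),\hat\B\cdot n\rangle&=\kappa_2\theta_\infty.
\end{aligned}
\end{equation}
Moreover,
\begin{equation}\label{me}
\br{v_n\Phi(0),\Phi(0)}+2\int_0^\infty\br{L\Phi,\Phi}\,d\eta=2p_\infty\,u_\infty\cdot n.
\end{equation}
If $\Phi(0)=0$ for $v_n<0$ and $p_\infty u_\infty\cdot n=0$, then $\Phi=0$.
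\end{lemma}

\begin{proof}
We have $\frac d{d\eta}\br{v_n\Phi,\phi}=\br{\Phi,L\phi}$. So $\br{v_n\Phi,\phi}$ is constant for $\phi\in\ker L$. Now let $\phi=t\cdot\hat\A n$ or $\phi=\hat\B\cdot n$. Then $L\phi=v_n\phi'$ with $\phi'\in\ker L$, so $\br{\Phi,L\phi}$ is constant. It equals $\langle\Phi^\perp,L\phi\rangle\in L^2(0,\infty)$, so it is zero. Thus all the moments in \eqref{cons} are independent of $\eta$, and we define $\Phi_\infty$ by \eqref{cons}.

By \eqref{kappa} and \eqref{vP}, these moments equal the corresponding coefficients of $P\Phi(\eta)$ up to $O(|\Phi^\perp(\eta)|_v)$. Hence $|\Phi-\Phi_\infty|_\nu\ls|\Phi^\perp|_\nu$. Multiply \eqref{milne} by $\Phi$ and integrate over $(0,\eta_k)$, where $\eta_k\to\infty$ and $|\Phi^\perp(\eta_k)|_\nu\to0$. With \eqref{vP}, this gives \eqref{me}. Under the last hypothesis, \eqref{me} gives $\Phi(0)=0$ and $\Phi^\perp=0$. Then $\Phi=\Phi_\infty=0$.
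\end{proof}

\begin{lemma}\label{Kn}
Each $g\in L^2(\gamma_-)$ has at most one Knudsen layer. The data that have one form a closed subspace, on which $g\mapsto(\Phi(0),\Phi_\infty)$ is bounded into $L^2(\gamma)\times L^2(\p\Omega)$.
\end{lemma}

\begin{proof}
Integrate \eqref{me} over $\p\Omega$. By \eqref{layer}, the right side integrates to zero, so
\begin{equation}\label{me2}
\nm{\Phi(0)}^2_{L^2(\gamma_+)}+2\int_{\p\Omega}\int_0^\infty\br{L\Phi,\Phi}\,d\eta\,dS=\nm g^2_{L^2(\gamma_-)}.
\end{equation}
By Lemma \ref{Milne}, the $L^2$ norms of $\Phi(0)$, $\Phi_\infty$ and $\nu^{1/2}(\Phi-\Phi_\infty)$ are at most $C\nm g_{L^2(\gamma_-)}$. Conditions \eqref{milne} and \eqref{layer} are linear and pass to limits in these norms.
\end{proof}

\end{document}
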